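\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Sharp interface limit of the Euler--Korteweg system]
{Sharp interface limit of the Euler--Korteweg system for propagating phase boundaries}
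\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the vanishing capillarity limit of the irrotational Euler--Korteweg system in the presence of a curved liquid--vapor interface with mass transfer. In any dimension and for any positive capillarity coefficient, every smooth admissible subsonic phase boundary of the compressible Euler equations is a limit of smooth diffuse interface solutions, for as long as it exists. The solutions are described to all orders by matched expansions. Since the system has no dissipation, the error is controlled by a spectral condition for the Hessian of the Hamiltonian, together with a correction of the energy which compensates for the slow change of the interface profile.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit $\ve\to0$ of the Euler--Korteweg system for $(\rho^\ve,\phi^\ve)$ in $\T^n\times(0,T)$, $n\ge1$:
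\begin{equation}\label{model}
\left\{\begin{aligned}
&\pa_t\rho^\ve+\dv(\rho^\ve\nabla\phi^\ve)=0,\\
&\pa_t\phi^\ve+\tfrac12|\nabla\phi^\ve|^2+g(\rho^\ve)
=\ve^2\Big(K(\rho^\ve)\Delta\rho^\ve+\tfrac12K'(\rho^\ve)|\nabla\rho^\ve|^2\Big).
\end{aligned}\right.
\end{equation}
Here $\rho^\ve$ is the density, $\nabla\phi^\ve$ is the velocity, $g=F'$ is the chemical potential and $p=\rho g-F$ is the pressure. The free energy $F$ and the capillarity coefficient $K>0$ are smooth on an open interval $\mathcal I\subset(0,\infty)$. We have in mind a non-monotone pressure, such as that of van der Waals. A curl-free velocity on $\T^n$ is a gradient in a suitable Galilean frame. Thus \eqref{model} describes all irrotational flows, and all flows if $n=1$.

A moving liquid--vapor interface has two classical descriptions. In the sharp interface description it is a discontinuity of a solution of the compressible Euler equations. If the fluid crosses it at subsonic speed, the discontinuity is undercompressive and the Rankine--Hugoniot conditions need one supplementary relation. In the diffuse interface description it is a layer of width $\ve$ in a solution of Korteweg's equations. The supplementary relation is usually read off from the planar traveling waves of the diffuse model \cite{Sl}. Without viscosity it states that energy is conserved.

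Both descriptions have been studied separately. Benzoni-Gavage \cite{B} showed that energy conserving phase boundaries carry surface waves, so that they are only weakly stable in several dimensions; see also \cite{Se}. Coulombel and Secchi \cite{CS} constructed curved ones by a Nash--Moser iteration. The diffuse model is locally well posed \cite{BDD,BMM}. Its planar interfaces are orbitally stable under one-dimensional perturbations \cite{BDDJ}, and one-dimensional superpositions of traveling waves were constructed in \cite{Au}.

The basic question is whether the diffuse description converges to the sharp one. For viscous shocks the corresponding question was answered by Goodman and Xin \cite{GX} in one dimension and by Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} in several dimensions. These proofs use parabolic dissipation and uniform stability, and both are missing here. For \eqref{model} the limit has been justified when the Euler solution is smooth \cite{BC,GT}, which excludes interfaces. Static and formal analyses of interfaces in Korteweg fluids are given in \cite{HKK,DGKR}. As far as we know, convergence to a phase boundary with mass transfer between non-constant states has remained open, even for $n=1$. We prove it for \eqref{model} in every dimension.

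The sharp interface model is
\begin{equation}\label{sharp}
\left\{\begin{aligned}
&\pa_t\rho_\pm+\dv(\rho_\pm\nabla\phi_\pm)=0&&\text{in }\Omega_\pm,\\
&\pa_t\phi_\pm+\tfrac12|\nabla\phi_\pm|^2+g(\rho_\pm)=0&&\text{in }\Omega_\pm,\\
&[\phi]=0,\qquad[\rho u]=0,\qquad[p(\rho)+\rho u^2]=0&&\text{on }\Gamma.
\end{aligned}\right.
\end{equation}
The closed hypersurface $\Gamma=\Gamma_t$ separates $\T^n$ into $\Omega_+$ and $\Omega_-$. Its unit normal $\nu$ points into $\Omega_+$, its normal velocity is $V$, and $u_\pm=\pa_\nu\phi_\pm-V$, $[f]=f_+-f_-$. We write $j=\rho_\pm u_\pm$ for the mass flux. By the second equation,
\begin{equation}\label{bern}
b:=g(\rho_\pm)+\tfrac12u_\pm^2=\tfrac12V^2-\tfrac12|\nabla_\Gamma\phi_\pm|^2-(\pa_t+V\pa_\nu)\phi_\pm\quad\text{on }\Gamma.
\end{equation}
The right side depends only on the common trace $\phi_\Gamma$ of $\phi_\pm$. So $b$ has no jump, which is the supplementary relation. At each point of $\Gamma$ put
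\[
W(\varrho)=F(\varrho)-\frac{j^2}{2\varrho}-b\varrho+p(\rho_\pm)+\frac{j^2}{\rho_\pm}.
\]
Then $W(\rho_\pm)=W'(\rho_\pm)=0$ and $W''(\rho_\pm)=(p'(\rho_\pm)-u_\pm^2)/\rho_\pm$. A solution of \eqref{sharp} is an \emph{admissible subsonic phase boundary} if
\begin{equation}\label{adm}
\left\{\begin{aligned}
&p'(\rho_\pm)>0&&\text{in }\overline{\Omega_\pm},\\
&\rho_+\ne\rho_-,\qquad0<u_\pm^2<p'(\rho_\pm)&&\text{on }\Gamma,\\
&W>0\text{ strictly between $\rho_-$ and $\rho_+$}&&\text{on }\Gamma.
\end{aligned}\right.
\end{equation}
The last condition says that a planar traveling wave $\theta$ joins $\rho_-$ to $\rho_+$.

Our method is the one which Fei, Tao and Wang \cite{FTW} used for a tumor-growth model, and which goes back to \cite{ABC,C,dMS}. One first builds an approximate solution of very high order by matched expansions. One then splits the error into a multiple of $\theta'$ and a remainder, and uses the spectral gap of a one-dimensional operator to obtain an energy estimate with a growth rate independent of $\ve$. Constructions in this spirit for semilinear conservative equations appear in \cite{dPJM,dPJMW}.

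Three new points arise for \eqref{model}. First, the quadratic form $Q$ in the spectral condition is now the energy of the linearized system, not its dissipation. The spectral gap gives no control of the displacement $h$ of the interface. We recover it from the mass transfer: since $j\neq0$, a displacement produces a jump $[u]h$ in the perturbation of the potential.

Second, we must differentiate $Q$ in time. The profile $\theta$ depends on $j$ and hence on $t$, and the available bound for $\pa_tQ$ is $\ve^{-1/2}$ times the energy. This would allow a growth $\exp(Ct/\sqrt\ve)$. We cancel the singular term by adding a lower order quadratic form to $Q$. One part of it follows the moving kernel, as in Kato's adiabatic theorem \cite{K}. The other is a virial term, which is needed because the ratio $[\rho]/[u]$ varies.

Third, the system is quasilinear. We estimate high norms through time derivatives in a frame attached to the interface, where the principal coefficients vary slowly.

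In what follows $O(\ve^\infty)$ means $O(\ve^N)$ for every $N$; for functions it refers to every $C^l$ norm. Our main result is the following.

\begin{Theorem}\label{main}
Let $(\rho_\pm,\phi_\pm,\Gamma)$ be a solution of \eqref{sharp} on $[0,T]$, smooth up to the smooth interface $\Gamma$, which satisfies \eqref{adm}. Let $(\rho^A,\phi^A)$ be the approximate solution constructed in Section \ref{S5}, and let $\sigma\ge2n+5$ be an odd integer. There are $M_1,M_2,\ve_0>0$ with the following property. If $0<\ve<\ve_0$ and the smooth data $(\rho^\ve_0,\phi^\ve_0)$ satisfy
\[
d_\ve:=\big\|(\rho_0^\ve,\phi_0^\ve)-(\rho^A,\phi^A)(0)\big\|_{H^\sigma}\le\ve^{M_1},
\]
then \eqref{model} has a smooth solution on $[0,T]$ with these data, and
\[
\sup_{0\le t\le T}\big\|(\rho^\ve,\phi^\ve)-(\rho^A,\phi^A)\big\|_{H^\sigma}\le\ve^{-M_2}d_\ve+O(\ve^\infty).
\]
\end{Theorem}

\begin{Corollary}\label{cor}
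Take $d_\ve=0$. Let $(\rho,\phi)=(\rho_\pm,\phi_\pm)$ in $\Omega_\pm$ and let $y$ be the signed distance to $\Gamma$. In a fixed neighborhood of $\Gamma$ we have, uniformly for $\pm y>0$ and $t\in[0,T]$,
\begin{align*}
\rho^\ve&=\rho+\theta(y/\ve)-\rho_\pm|_\Gamma+O(\ve),\\
\nabla\phi^\ve&=\nabla\phi+\big(j/\theta(y/\ve)-u_\pm\big)\nu+O(\ve),
\end{align*}
where $\theta$ is a traveling wave profile \eqref{profile} at the nearest point of $\Gamma$. Elsewhere $\rho^\ve-\rho$ and $\nabla\phi^\ve-\nabla\phi$ are $O(\ve)$. In particular, for $1\le q<\infty$,
\[
\sup_{0\le t\le T}\big(\|\rho^\ve-\rho\|_{L^q}+\|\nabla\phi^\ve-\nabla\phi\|_{L^q}\big)\le C\ve^{1/q}.
\]
\end{Corollary}

\begin{Remark}
No smallness of $T$, of the jump or of the curvature is assumed. As in \cite{ABC,FTW}, the data are well prepared. Flows with vorticity, and interfaces on which $j$ vanishes somewhere, are not treated.
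\end{Remark}

\begin{Remark}
There are many curved solutions to which the theorem applies. Let $F$ be analytic and fix an admissible planar state. For a van der Waals fluid such states exist near the Maxwell states for all small $j\ne0$, see \cite{B}. By the implicit function theorem, the nearby states $(\rho_-,\rho_+,j)$ are parametrized by $b$. Prescribe an analytic moving boundary $\Gamma$ and an analytic $\phi_\Gamma$ for which the right side of \eqref{bern} is near the planar value. This determines Cauchy data for $\phi_\pm$ on $\Gamma$, which is noncharacteristic, and the Cauchy--Kovalevskaya theorem gives solutions near $\Gamma$. Extend their initial values smoothly to $\T^n$, keeping $p'>0$, and solve the Euler equations. By finite speed of propagation this yields an admissible solution of \eqref{sharp} for a short time.
\end{Remark}

Section \ref{S2} sets up the expansions and finds their leading terms. Section \ref{S3} contains the spectral condition, the error estimates and the proof of Theorem \ref{main}. The higher order terms are found in Section \ref{S4} and assembled in Section \ref{S5}. The Appendix solves the linearized sharp interface problem.

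Positive constants $c,C$ are independent of $t\in[0,T]$ and of small $\ve$.

\section{Matched asymptotic expansion}\label{S2}

Let $\mathsf x(\cdot,t):\Gamma_0\to\Gamma_t$ be the flow of $V\nu+\nabla_\Gamma\phi_\Gamma$. For small $\delta_0$, the map $(s,y)\mapsto\mathsf x(s,t)+y\nu$ gives coordinates for $|y|<2\delta_0$. Let $X$ be a smooth vector field which equals the velocity of these coordinates for $|y|\le\delta_0$, equals $\nabla\phi_\pm$ outside $\{|y|<2\delta_0\}$, and is a convex combination of the two in between. Put $Y_\pm=\nabla\phi_\pm-X$. Then $Y_\pm=u_\pm\nu$ on $\Gamma$, so for small $\delta_0$ condition \eqref{adm} gives
\begin{equation}\label{subsonic}
|Y_\pm|^2<\rho_\pm g'(\rho_\pm)\quad\text{in }\overline{\Omega_\pm}.
\end{equation}

\emph{From now on everything is pulled back by the flow of $X$.} Then $\Gamma$, $\Omega_\pm$, the tube $\Gamma(\delta_0)=\{|y|<\delta_0\}$ and its coordinates $(s,y)$ do not depend on $t$. The symbols $\nabla,\dv,\Delta,|\cdot|$ refer to a smooth time-dependent metric $G$. In the tube $G$ is $dy^2$ plus a metric in $s$, and the $y$-component of $X$ is $V(s,t)$. Fix a smooth positive measure $dx$ which equals $ds\,dy$ in the tube. Write the volume of $G$ as $J\,dx$, and put $J_0=J|_{y=0}$. System \eqref{model} becomes $\cR(\rho,\phi)=0$, where
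\begin{equation}\label{R}
\begin{aligned}
\cR_1&=J^{-1}\pa_t(J\rho)+\dv\big(\rho(\nabla\phi-X)\big),\\
\cR_2&=\pa_t\phi-\tfrac12|X|^2+\tfrac12|\nabla\phi-X|^2+g(\rho)-\ve^2\big(K\Delta\rho+\tfrac12K'|\nabla\rho|^2\big).
\end{aligned}
\end{equation}
A dot denotes $\pa_t$ in these coordinates. Sobolev norms before and after the pull-back are equivalent.

\subsection{Outer expansion in $\Omega_\pm$}
We seek formal power series $U_\pm=(\rho_\pm,\phi_\pm)+O(\ve)$, with coefficients smooth on $\overline{\Omega_\pm}\times[0,T]$, such that $\cR(U_\pm)=0$. At order zero this holds by \eqref{sharp}.

\subsection{Inner expansion in $\Gamma(\delta_0)$}
Let $z=y/\ve$. A prime on a function of $z$ denotes $\pa_z$. Let $\cS$ be the space of smooth functions of $(s,t,z)$ which decrease rapidly in $z$ with all derivatives. Fix a smooth $\eta(z)$ with $\eta=0$ for $z\le-1$ and $\eta=1$ for $z\ge1$. Let $\cP$ consist of the functions
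\[
f=\eta\,\Pi_+f+(1-\eta)\,\Pi_-f+f^*,\qquad f^*\in\cS,
\]
where $\Pi_\pm f$ are polynomials in $z$ with coefficients smooth in $(s,t)$. The maps $\Pi_\pm$ commute with products and derivatives. We set
\[
\rho=R(s,t,z),\qquad\phi=\phi_\Gamma+\ve Vz+\ve\Phi(s,t,z),
\]
where $\tU=(R,\Phi)$ is a formal series with coefficients in $\cP^2$. The normal component of $\nabla\phi-X$ is $\Phi'$, and its tangential component is $O(\ve)$. Hence $(\ve\cR_1,\cR_2)=:\cN(\tU)=\sum_{l\ge0}\ve^l\cN_l(\tU)$ with
\begin{equation}\label{N}
\begin{aligned}
\cN_0&=\big((R\Phi')',\ \tfrac12\Phi'^2+g(R)-K(R)R''-\tfrac12K'(R)R'^2-b\big),\\
\cN_1&=\big(\dot R+a_1R+a_2R\Phi',\ \dot\Phi+a_3z-a_2K(R)R'\big).
\end{aligned}
\end{equation}
Here $a_1=\pa_t\log J$, $a_2=\pa_y\log J$ and $a_3=\dot V-\frac12\pa_y|X|^2$ are evaluated at $y=0$.

Let $T_\pm$ be the outer series written in the inner variables, that is, the Taylor expansion in $\ve$ of
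\[
\Big(U_{\pm,1}(s,\ve z,t),\ \ve^{-1}\big(U_{\pm,2}(s,\ve z,t)-\phi_\Gamma\big)-Vz\Big).
\]
The inner-outer matching condition is $\Pi_\pm\tU=T_\pm$.

\subsection{Solving the leading order terms}
By \eqref{adm} there is a smooth $\theta(s,t,z)$ with
\begin{equation}\label{profile}
\tfrac12K(\theta)\theta'^2=W(\theta),\qquad\theta'\ne0,\qquad\theta(\pm\infty)=\rho_\pm|_\Gamma.
\end{equation}
It converges exponentially with all derivatives. It is unique up to a translation in $z$ depending on $(s,t)$, which will be fixed in Section \ref{S4}. Put $u=j/\theta$, so that $u(\pm\infty)=u_\pm$ and $u'=-u\theta'/\theta$. Then $\cN_0(\theta,\int_0^zu)=0$. Define
\[
L_0=-\pa_zK(\theta)\pa_z+P_0,\qquad P_0=g'(\theta)-K'(\theta)\theta''-\tfrac12K''(\theta)\theta'^2,\qquad L=L_0-\frac{u^2}\theta.
\]
Differentiating the profile equation in $z$ gives
\begin{equation}\label{kernel}
\theta u'+u\theta'=0,\qquad L_0\theta'+uu'=0,\qquad L\theta'=0.
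\end{equation}

\begin{Lemma}\label{ode}
(1) If $f\in H^1(\R)$ and $\int f\theta'dz=0$, then $\langle Lf,f\rangle\ge c\|f\|_{H^1(\R)}^2$.

(2) If $f\in\cS$ and $\int f\theta'dz=0$, then $L\varrho=f$ has a solution $\varrho\in\cS$.
\end{Lemma}

\begin{proof}
The essential spectrum of $L$ starts at $\min W''(\rho_\pm)>0$. Since $\theta'$ has no zero, $0$ is the lowest eigenvalue and is simple. This gives (1), with a uniform constant by continuity in $(s,t)$. For (2) take
\[
\varrho(z)=-\theta'(z)\int_0^z\frac1{K(\theta)\theta'^2}(z_1)\int_{-\infty}^{z_1}f\theta'\,dz_2\,dz_1.
\]
The inner integral also equals $-\int_{z_1}^\infty f\theta'$. The ratio $\theta''/\theta'$ is a smooth function of $(s,t,\theta)$ with limits $\mp(W''/K)^{1/2}(\rho_\pm)$. So on each half-line $\varrho$ is obtained from $f$ by two integral operators whose kernels decay exponentially off the diagonal, with all derivatives. Hence $\varrho\in\cS$.
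\end{proof}

\section{Spectral condition and error estimates}\label{S3}

This section uses only the following properties of the approximate solution. They are proved in Sections \ref{S4} and \ref{S5}.

\begin{Proposition}\label{app}
There are a profile $\theta$ as in \eqref{profile} and smooth functions $(\rho^A,\phi^A)$ with the following properties.

(1) $\cR(\rho^A,\phi^A)=O(\ve^\infty)$. Each $C^l$ norm of $(\rho^A,\phi^A)$ is bounded by a power of $1/\ve$, and $\rho^A$ stays in a compact subset of $\mathcal I$.

(2) Let $Y=\nabla\phi^A-X$ and $\mathbf c=(\rho^A,Y,\ve\nabla\rho^A,\ve^2\Delta\rho^A)$. Then $|\mathbf c|+|\dot{\mathbf c}|\le C$, and $\mathbf c=(\rho_\pm,Y_\pm,0,0)+O(\ve)$ on compact subsets of $\Omega_\pm$. In $\Gamma(\delta_0)$,
\begin{equation}\label{freeze}
\big|\pa_t^l\big(\mathbf c-(\theta,u\pa_y,\theta'\pa_y,\theta'')|_{z=y/\ve}\big)\big|\le C(\ve+|y|),\qquad l=0,1.
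\end{equation}

(3) The pointwise expansions of Corollary \ref{cor} hold for $(\rho^A,\phi^A)$.
\end{Proposition}

\subsection{Spectral condition}
For pairs $\zeta=(r,\varphi)$ put $\{\zeta,\tilde\zeta\}=\int(r\tilde\varphi-\varphi\tilde r)\,dx$. In the variable $U=(J\rho,\phi)$, the system $\cR=0$ says that $\{\dot U,\tilde\zeta\}=dH_t(U)\tilde\zeta$ for all $\tilde\zeta$, where
\begin{equation}\label{H}
H_t(U)=\int\Big(\tfrac12\rho|\nabla\phi|^2-\rho X\cdot\nabla\phi+F(\rho)+\tfrac{\ve^2}2K(\rho)|\nabla\rho|^2\Big)J\,dx.
\end{equation}
The Hessian of $H_t$ at $U^A=(J\rho^A,\phi^A)$ depends only on $(r,d\varphi)$. We extend it to pairs $\xi=(r,w)$, where $w$ is any one-form:
\begin{equation}\label{Q}
Q(\xi)=\int\Big(\sA(w,w)+2r\,w(Y)+\ve^2\sB(dr,dr)+Pr^2\Big)dx.
\end{equation}
Here $\sA=J\rho^AG^{-1}$, $\sB=J^{-1}K(\rho^A)G^{-1}$ and
\[
P=J^{-1}\Big(g'(\rho^A)-\ve^2K'(\rho^A)\Delta\rho^A-\tfrac{\ve^2}2K''(\rho^A)|\nabla\rho^A|^2\Big)+O(\ve).
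\]
The last term comes from derivatives of $J$, and its time derivative is also $O(\ve)$. In the tube, $\sA$ and $\sB$ have no mixed $(s,y)$ entries. By \eqref{freeze},
\begin{equation}\label{frozen}
(\sA^{yy},Y,\sB^{yy},P)=\big(J_0\theta,\ u\pa_y,\ K(\theta)/J_0,\ P_0/J_0\big)+O(\ve+|y|),
\end{equation}
and this relation may be differentiated once in $t$. We write $Q(\cdot,\cdot)$ for the bilinear form, and $\dot Q$ for the form with differentiated coefficients. Whenever an expression defined for pairs $\xi$ is applied to $\zeta=(r,\varphi)$, we mean $\xi=(r,d\varphi)$.

Let $\|\cdot\|$ be the $L^2$ norm on $\T^n$ or on $\Gamma$. Norms of $\nabla_s$ and $\pa_y$ derivatives are taken over the tube. For $\xi=(r,w)$ and for functions $a$ on $\Gamma$ define
\begin{gather*}
\tn\xi^2=\|r\|^2+\ve^2\|\nabla r\|^2+\|w\|^2,\qquad
\|\xi\|_\sharp=\sqrt\ve\,\tn\xi+\ve\|\nabla_sr\|,\\
\|a\|_\ve^2=\|a\|^2+\ve\|\nabla_sa\|^2.
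\end{gather*}
Both $Q$ and $\dot Q$ are uniformly bounded with respect to $\tn\cdot$.

Let $0\le\chi(y)\le1$ be a cutoff which equals $1$ for $|y|\le\delta/2$, is supported in $|y|<\delta$, and is such that $\bar\chi=\sqrt{1-\chi^2}$ is smooth. The number $\delta\le\delta_0/2$ is fixed in the proof of Theorem \ref{spec}. Functions of $z$ are evaluated at $y/\ve$. For $\omega=(\omega_1,\omega_2)\in\cS^2$ we define a pair concentrated in the layer and a function on $\Gamma$:
\[
\langle\omega\rangle a=\ve^{-1}\chi\,a\,(\omega_1,\ \omega_2\,dy),\qquad
\ell_\omega(\xi)=\int\chi\,(\omega_2r+\omega_1w_y)\,dy.
\]
By scaling and the Cauchy--Schwarz inequality,
\begin{gather}
\tn{\langle\omega\rangle a}\le C\big(\ve^{-1/2}\|a\|+\ve^{1/2}\|\nabla_sa\|\big),\quad
\|\langle\omega\rangle a\|_\sharp\le C\|a\|_\ve,\quad\|\xi\|_\sharp\le C\tn\xi,\label{layer}\\
\|\ell_\omega(\xi)\|\le C\sqrt\ve\,(\|r\|+\|w\|),\label{l0}\\
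\sqrt\ve\,\|\nabla_s\ell_\omega(\zeta)\|\le C\big(\ve\|r\|+\ve\|\pa_y\varphi\|+\ve\|\nabla_sr\|+\|\nabla_s\varphi\|\big).\label{l1}
\end{gather}
In \eqref{l1} the term containing $\pa_y\nabla_s\varphi$ has been integrated by parts in $y$.

The translation mode is
\[
Za=\langle f\rangle a,\qquad f=(f_1,f_2)=(J_0\theta',u').
\]
With $\gamma_\omega=\int(\omega_2f_1+\omega_1f_2)\,dz$ we have $\ell_\omega(Za)=(\gamma_\omega+O(\ve^\infty))a$. Since $j\ne0$, we may put $e=(u'/\int u'^2dz,\,0)$, and then $\gamma_e=1$. We decompose $\zeta=(r,\varphi)\in H^1\times H^1$ as
\begin{equation}\label{dec}
h=\ell_e(\zeta),\qquad(r,d\varphi)=Zh+\xi^\flat,\qquad\xi^\flat=(r^\flat,w^\flat),
\end{equation}
and define the energy norm
\[
\|\zeta\|_*^2=\tn{\xi^\flat}^2+\|h\|_\ve^2+\|\varphi\|^2.
\]
Note that $\nabla_s\varphi$ is the tangential part of $w^\flat$. From \eqref{layer}--\eqref{l1} we obtain
\begin{gather}
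\|\ell_\omega(\zeta)-\gamma_\omega h\|\le C\sqrt\ve\,\|\zeta\|_*,\qquad\|\ell_\omega(\zeta)\|_\ve\le C\|\zeta\|_*,\label{l2}\\
c\,\ve^{3/2}\|\zeta\|_{H^1}\le\|\zeta\|_*\le C\|\zeta\|_{H^1}.\label{equiv}
\end{gather}

\begin{Theorem}[Spectral condition]\label{spec}
For small $\ve$ and all $\zeta=(r,\varphi)\in H^1\times H^1$,
\[
c\|\zeta\|_*^2-C\|\varphi\|^2\le Q(\zeta)\le C\|\zeta\|_*^2.
\]
\end{Theorem}

We need two lemmas. The first says that $Z$ is almost a kernel of $Q$. The second says that the potential detects the displacement.

\begin{Lemma}\label{almost}
Let $\dot Za=\langle\dot f\rangle a$. For all $a$ and $\xi$,
\[
|Q(Za,\xi)|+|\dot Q(Za,\xi)+Q(\dot Za,\xi)|\le C\|a\|_\ve\|\xi\|_\sharp.
\]
\end{Lemma}

\begin{proof}
Split $Q(Za,\xi)$ into three parts. The first is the tangential part of the $\sB$ term. It is at most $C\sqrt\ve\|a\|_{H^1}\cdot\ve\|\nabla_sr\|$. The second contains the errors $O(\ve+|y|)$ in \eqref{frozen}. It is at most $C\sqrt\ve\|a\|\,\tn\xi$, because $\ve+|y|=\ve(1+|z|)$. After an integration by parts in $y$, the third is
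\[
\ve^{-1}\int a\Big(\chi J_0(\theta u'+u\theta')w_y+\big(\chi uu'+L_0(\chi\theta')\big)r\Big)dx.
\]
By \eqref{kernel}, only terms with derivatives of $\chi$ remain, and their coefficients are $O(\ve^\infty)$. For fixed $a$ and $\xi$, the time derivatives of the three parts obey the same bounds. Their sum is $\dot Q(Za,\xi)+Q(\dot Za,\xi)$.
\end{proof}

\begin{Lemma}\label{trace}
Let $0<\mu<\delta/2$. If $\ve$ is small depending on $\mu$, then
\[
\|h\|+\Big\|\sup_{|y|<\delta}|\varphi|\Big\|_{L^2(\Gamma)}\le C\mu^{1/2}\|w^\flat\|+C\mu^{-1/2}\|\varphi\|,
\]
with $C$ independent of $\mu$.
\end{Lemma}

\begin{proof}
Fix $s$. We have $\pa_y\varphi=\ve^{-1}\chi hu'+w^\flat_y$. For $\mu/2<y<\mu$ this gives
\[
\varphi(y)-\varphi(-y)=([u]+o(1))h+\int_{-y}^yw_y^\flat.
\]
Since $[u]\ne0$, averaging in $y$ yields $|h|\le C\mu^{1/2}\|w^\flat\|_{L^2_y}+C\mu^{-1/2}\|\varphi\|_{L^2_y}$. On any interval of length $\mu$, the function $\varphi$ differs from its mean by at most $C|h|+\mu^{1/2}\|w^\flat\|_{L^2_y}$. Now take the $L^2$ norm in $s$.
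\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
Lemma \ref{almost} and \eqref{layer} give the upper bound, and also
\begin{equation}\label{mixed}
|Q(\zeta,\xi)|\le C\|\zeta\|_*\tn\xi\quad\text{for all }\xi.
\end{equation}
We prove the lower bound in two steps.

\underline{Step 1.} Let $w=d\varphi$. Completing the square, as is done for planar waves in \cite{BDDJ}, we get
\begin{gather*}
Q(\zeta)\ge c\|w+r\sA^{-1}Y\|^2+Q_1(r),\\
Q_1(r)=\int\Big(\ve^2\sB(dr,dr)+\big(P-\sA^{-1}(Y,Y)\big)r^2\Big)dx.
\end{gather*}
Since $\chi^2+\bar\chi^2=1$, we have $Q_1(r)\ge Q_1(\chi r)+Q_1(\bar\chi r)-C_\delta\ve^2\|r\|^2$. On the support of $\bar\chi$ the potential of $Q_1$ is at least $c$, by \eqref{subsonic} and Proposition \ref{app}(2).

Extend $\chi r$ by zero to $y\in\R$. For each $s$ write
\[
\chi r=\ve^{-1}h_0(s)f_1+r_1,\qquad\int_\R r_1\theta'\,dy=0.
\]
With the leading coefficients in \eqref{frozen}, the non-tangential part of $Q_1$ is the form of $J_0^{-1}L$. By Lemma \ref{ode}(1), its value at $\chi r$ is at least $c(\|r_1\|^2+\ve^2\|\pa_yr_1\|^2)$. The errors in \eqref{frozen} contribute at most
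\begin{multline*}
C\int_{|y|<\delta}(\ve+|y|)\big(|\chi r|^2+\ve^2|\pa_y(\chi r)|^2\big)dx\\
\le C\|h_0\|^2+C(\ve+\delta)\big(\|r_1\|^2+\ve^2\|\pa_yr_1\|^2\big).
\end{multline*}
These constants do not depend on $\delta$. We fix $\delta$ so small that the last term is absorbed. Put
\begin{align*}
D^2={}&\|w+r\sA^{-1}Y\|^2+\|r_1\|^2+\ve^2\|\pa_yr_1\|^2\\
&+\ve^2\|\nabla_s(\chi r)\|^2+\|\bar\chi r\|^2+\ve^2\|\nabla(\bar\chi r)\|^2.
\end{align*}
Since $\ve^2\|r\|^2\le C\ve(\|h_0\|^2+D^2)$, we have shown
\begin{equation}\label{step1}
Q(\zeta)\ge cD^2-C\|h_0\|^2.
\end{equation}

\underline{Step 2.} Write $(r,w)=Zh_0+(r_0,w_0)$, so that $r_0=\chi r_1+\bar\chi^2r$. By \eqref{frozen} and \eqref{kernel}, $-f_1\sA^{-1}Y=f_2\,dy+O((\ve+|y|)|f_1|)$. With $D_1=D+\|h_0\|$ it follows that
\[
\|r_0\|+\ve\|\pa_yr_0\|+\|w_0\|+\ve\|\nabla_sr\|+\ve\|\nabla r\|_{L^2(\T^n\setminus\Gamma(\delta))}\le CD_1.
\]
Then \eqref{l0} gives $\|h-h_0\|\le C\sqrt\ve D_1$, and \eqref{l1} gives $\sqrt\ve\|\nabla_sh\|\le CD_1$. Now $\xi^\flat=(r_0,w_0)+Z(h_0-h)$. This bounds every term of $\tn{\xi^\flat}$ by $CD_1$, except the tangential derivative. For that one,
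\[
\ve\|\nabla_sr^\flat\|\le\ve\|\nabla_sr\|+C\|h\|_\ve\le CD_1.
\]
Thus $\tn{\xi^\flat}+\|h\|_\ve\le CD_1$, and also $\|h_0\|\le2\|h\|+C\sqrt\ve D$. Inserting this in \eqref{step1} gives $Q(\zeta)\ge c\|\zeta\|_*^2-C\|h\|^2-C\|\varphi\|^2$. Lemma \ref{trace} with a small fixed $\mu$ finishes the proof.
\end{proof}

\subsection{The corrected energy}
The linearization at $U^A$, with a source $\mathfrak f$, is
\begin{equation}\label{lin}
\{\dot\zeta-\mathfrak f,\tilde\zeta\}=Q(\zeta,\tilde\zeta)\quad\text{for all }\tilde\zeta.
\end{equation}

\begin{Theorem}\label{linear}
For small $\ve$, smooth solutions of \eqref{lin} satisfy
\[
\|\zeta(t)\|_*\le C\|\zeta(0)\|_*+C\int_0^t\|\mathfrak f\|_*\,dt',\qquad0\le t\le T.
\]
\end{Theorem}

\begin{proof}
\underline{Step 1.} We define the correction. The integrals $\int f_1dz=J_0[\rho]$ and $\int f_2dz=[u]$ do not vanish. Define $\alpha(s,t)$ and $\lambda(s,t)$ by
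\[
\lambda+\alpha=-\pa_t\log|J_0[\rho]|,\qquad\lambda-\alpha=-\pa_t\log|[u]|.
\]
Both components of $\big(\dot f_1+(\lambda+\alpha)f_1,\ \dot f_2+(\lambda-\alpha)f_2\big)$ then have integral zero. So this pair equals $\tilde\omega'$ for some $\tilde\omega\in\cS^2$. Put $\omega=\tilde\omega-\frac12\gamma_{\tilde\omega}e$. Since $\gamma_e=1$, we have $\omega+\gamma_\omega e=\tilde\omega$, and therefore
\begin{equation}\label{key}
(-\alpha f_1,\alpha f_2)+\omega'+\gamma_\omega e'=\dot f+\lambda f.
\end{equation}
Extend $\alpha$ smoothly to $\T^n$, independently of $y$ for $|y|\le\delta$. Set
\[
S(\zeta)=2\int\alpha r\varphi\,dx+2\int_\Gamma\ell_e(\zeta)\ell_\omega(\zeta)\,ds,\qquad
\cE(\zeta)=Q(\zeta)+S(\zeta)+\Lambda\|\varphi\|^2.
\]
By \eqref{dec},
\[
\int|r\varphi|\,dx\le\|r^\flat\|\|\varphi\|+C\int_\Gamma|h|\sup_{|y|<\delta}|\varphi|\,ds.
\]
Together with Lemma \ref{trace} and \eqref{l2}, this gives
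\[
|S(\zeta)|\le C(\|h\|+\|\varphi\|)\|\zeta\|_*,\qquad|\dot S(\zeta)|\le C\|\zeta\|_*^2,
\]
where $\dot S$ is the form with differentiated coefficients. By Theorem \ref{spec} and Lemma \ref{trace} we can fix $\Lambda$, independent of $\ve$, such that
\begin{equation}\label{Eequiv}
c\|\zeta\|_*^2\le\cE(\zeta)\le C\|\zeta\|_*^2.
\end{equation}

\underline{Step 2.} Let $\mathfrak f=0$, and write $\equiv$ for equality up to $O(\|\zeta\|_*^2)$. Since $Q(\zeta,\dot\zeta)=\{\dot\zeta,\dot\zeta\}=0$, Lemma \ref{almost} and \eqref{layer} give
\begin{equation}\label{dQ}
\begin{aligned}
\frac d{dt}Q(\zeta)&=\dot Q(Zh,Zh+2\xi^\flat)+\dot Q(\xi^\flat)\\
&\equiv-Q(\dot Zh,Zh+2\xi^\flat)\equiv-2Q(\dot Zh,\xi^\flat).
\end{aligned}
\end{equation}
This is the singular term. Next, $\tn{(\varphi,0)}\le\|\varphi\|+\ve\|\nabla\varphi\|\le C\|\zeta\|_*$, so by \eqref{mixed}
\begin{equation}\label{dphi}
\frac d{dt}\|\varphi\|^2=-2Q\big(\zeta,(\varphi,0)\big)\equiv0.
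\end{equation}

\underline{Step 3.} Let $\Xi_\omega=(\pa_y(\chi\omega_1),\chi\omega_2)$, and define $\Xi_e$ likewise. For any function $a$ on $\Gamma$ we have $\{\zeta,a\Xi_\omega\}=\int_\Gamma a\,\ell_\omega(\zeta)\,ds$. Hence
\begin{gather*}
\frac d{dt}S(\zeta)=\dot S(\zeta)+2\{\dot\zeta,\zeta^\dagger\}\equiv2Q(\zeta,\zeta^\dagger),\\
\zeta^\dagger=(r^\dagger,\varphi^\dagger)=(-\alpha r,\alpha\varphi)+h\,\Xi_\omega+\ell_\omega(\zeta)\,\Xi_e.
\end{gather*}
Call a pair $\xi$ regular if $\tn\xi\le C\|\zeta\|_*$. We compute $(r^\dagger,d\varphi^\dagger)$ modulo regular pairs.

The first term of $\zeta^\dagger$ gives $\langle(-\alpha f_1,\alpha f_2)\rangle h$ and the regular pair $(-\alpha r^\flat,\alpha w^\flat+\varphi\,d\alpha)$. The second gives $\langle\omega'\rangle h$, negligible terms containing $\chi'$, and $(0,d_s(h\chi\omega_2))$. The last pair has norm at most $C\sqrt\ve\|h\|_{H^1}$, so it is regular. The third gives $\langle e'\rangle\ell_\omega(\zeta)$ and a negligible term. By \eqref{layer} and \eqref{l2}, the pair $\langle e'\rangle(\ell_\omega(\zeta)-\gamma_\omega h)$ is regular. So \eqref{key} yields
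\[
(r^\dagger,d\varphi^\dagger)=\dot Zh+Z(\lambda h)+\text{a regular pair}.
\]
In particular $\|\zeta^\dagger\|_\sharp\le C\|\zeta\|_*$. Lemma \ref{almost} gives $Q(Zh,\zeta^\dagger)\equiv0$ and $Q(\xi^\flat,Z(\lambda h))\equiv0$. Therefore
\[
\frac d{dt}S(\zeta)\equiv2Q(\dot Zh,\xi^\flat),
\]
which cancels \eqref{dQ}. With \eqref{dphi} and \eqref{Eequiv} we get $\frac d{dt}\cE\le C\cE$.

The computation is pointwise in time, and a source adds to it only the term $2\cE(\zeta,\mathfrak f)\le C\cE(\zeta)^{1/2}\|\mathfrak f\|_*$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Error estimates}
Let $U=(J\rho^\ve,\phi^\ve)$ be a smooth solution on $[0,T']$, $T'\le T$. Put $\zeta=U-U^A$ and $\sigma=2k+1$, so that $k\ge n+2$. Below, $M$ denotes exponents which may change from line to line but do not depend on $\ve$, $T'$ or $M_0$.

\begin{Theorem}\label{high}
If $M_0$ is large, $\ve$ is small and $\sup_{[0,T']}\|\zeta\|_{H^\sigma}\le\ve^{M_0}$, then
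\[
\sup_{[0,T']}\|\zeta\|_{H^\sigma}\le\ve^{-M}\Big(\|\zeta(0)\|_{H^\sigma}+\sup_{[0,T']}\|\zeta\|\Big)+O(\ve^\infty).
\]
\end{Theorem}

\begin{proof}
\underline{Step 1.} Let $\zeta_l=(r_l,\varphi_l)=\pa_t^l\zeta$. By \eqref{R} and induction, for $l\ge1$,
\[
\pa_t^lU=\mathbb B^l\Delta^lU+\mathcal F_l[U],\qquad
\mathbb B=\begin{pmatrix}0&-J\rho^\ve\\ \ve^2K(\rho^\ve)/J&0\end{pmatrix}.
\]
Here $\mathcal F_l$ is a sum of products of space derivatives of $U$, with coefficients smooth in $(x,t,\ve,U)$. Each factor has order at most $2l-1$, and the total order is at most $2l$. The function $U^A$ satisfies the corresponding identities up to $O(\ve^\infty)$.

Subtract the two identities and apply at most $\sigma-2l$ space derivatives. In each product, all derivatives of $\zeta$ except the highest have order at most $k$, so they are bounded in $L^\infty$. Hence
\begin{equation}\label{ts}
\|\zeta_l\|_{H^i}\le\ve^{-M}\|\zeta\|_{H^{i+2l}}+O(\ve^\infty),\qquad i\ge0,\quad i+2l\le\sigma.
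\end{equation}
In the same way $\|\zeta_k-\mathbb B^k\Delta^k\zeta\|_{H^1}\le\ve^{-M}\beta$, where $\beta=\|\zeta\|_{H^{\sigma-1}}+O(\ve^\infty)$. Elliptic regularity then gives
\begin{equation}\label{st}
\|\zeta\|_{H^\sigma}\le\ve^{-M}(N_k+\beta),\qquad N_k^2=\|\nabla\varphi_k\|^2+\ve^2\|\nabla r_k\|^2.
\end{equation}
Since $k-1>n/2$, \eqref{ts} also shows that for large $M_0$
\begin{equation}\label{Linf}
\|\zeta_l\|_{W^{1,\infty}}\le\ve\qquad\text{for }l\le(k+1)/2.
\end{equation}
In particular $|\pa_t\rho^\ve|\le C$, by Proposition \ref{app}(2).

\underline{Step 2.} Write $\mathbf U=(U,dU)$, $\bz_l=(\zeta_l,d\zeta_l)$ and $H_t(U)=\int\mathsf H(x,t,\mathbf U)\,dx$. Let primes on $\mathsf H$ denote derivatives in $\mathbf U$, and put $\sM=\mathsf H''(x,t,\mathbf U)$. Differentiate the equation for $\zeta$ $k$ times in $t$ and test it with $\dot\zeta_k$. Since $\{\dot\zeta_k,\dot\zeta_k\}=0$,
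\begin{equation}\label{test}
\int\Theta\cdot\dot\bz_k\,dx=0,\qquad\Theta=\pa_t^k\big(\mathsf H'(x,t,\mathbf U)-\mathsf H'(x,t,\mathbf U^A)\big)+O(\ve^\infty).
\end{equation}
By the chain rule,
\[
\Theta=\sM\bz_k+\Theta_0,\qquad\dot\Theta=\sM\bz_{k+1}+(k+1)\dot\sM\bz_k+\Theta_1.
\]
Up to $O(\ve^\infty)$, the terms $\Theta_0$ and $\Theta_1$ vanish for $\zeta=0$. They contain only $\bz_l$ with $l<k$, and each product has at most $k+1$ time derivatives in total. By \eqref{Linf} and \eqref{ts},
\[
\|\Theta_0\|+\|\Theta_1\|+\|\zeta_k\|\le\ve^{-M}\beta.
\]
Let $E_k=\int(\frac12\sM\bz_k\cdot\bz_k+\Theta_0\cdot\bz_k)\,dx$. Since $\dot\Theta_0=k\dot\sM\bz_k+\Theta_1$, identity \eqref{test} gives
\[
\dot E_k=\int\Big((k+\tfrac12)\dot\sM\bz_k\cdot\bz_k+\Theta_1\cdot\bz_k\Big)dx.
\]
By \eqref{H}, the block of $\sM$ which multiplies two gradients is
\[
\operatorname{diag}\big(\ve^2J^{-1}K(\rho^\ve)G^{-1},\ J\rho^\ve G^{-1}\big).
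\]
Its form is comparable to $N_k^2$. The form of its time derivative is at most $CN_k^2$, because $|\pa_t\rho^\ve|\le C$. All other entries of $\sM$ and $\dot\sM$ are $O(\ve^{-M})$ and multiply at least one undifferentiated factor $\zeta_k$. Young's inequality gives
\[
cN_k^2-\ve^{-M}\beta^2\le E_k\le CN_k^2+\ve^{-M}\beta^2,\qquad\dot E_k\le CN_k^2+\ve^{-M}\beta^2.
\]
By Gronwall's inequality, \eqref{ts} and \eqref{st},
\[
\sup\|\zeta\|_{H^\sigma}\le\ve^{-M}\big(\|\zeta(0)\|_{H^\sigma}+\sup\|\zeta\|_{H^{\sigma-1}}\big)+O(\ve^\infty).
\]
Finally use $\|\zeta\|_{H^{\sigma-1}}\le\mu\|\zeta\|_{H^\sigma}+C\mu^{1-\sigma}\|\zeta\|$ with $\mu=\ve^M/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
We use the local theory of \cite{BMM}. For fixed $\ve$, smooth $g$ and $K>0$ on $(0,\infty)$, and smooth data with positive density, \eqref{model} has a unique local smooth solution. Its lifespan is bounded below in terms of the minimum of the density and the $H^\sigma$ norm of the data, for any fixed $\sigma>2+n/2$. Our densities stay in a compact subset of $\mathcal I$, outside which we may modify $F$ and $K$. So the solution continues as long as $\|\zeta\|_{H^\sigma}\le\ve^{M_0}$.

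Suppose that $\mathcal Z=\sup_{[0,T']}\|\zeta\|_{H^\sigma}\le\ve^{M_0}$. By Taylor's formula, $\zeta$ solves \eqref{lin} with $\|\mathfrak f\|_{H^1}\le\ve^{-M}\mathcal Z^2+O(\ve^\infty)$. Theorem \ref{linear}, \eqref{equiv} and Theorem \ref{high} give
\[
\mathcal Z\le\ve^{-M}(d_\ve+\mathcal Z^2)+O(\ve^\infty).
\]
Fix this $M$, take $M_0>M$ large, and let $M_1=M_0+M+1$ and $M_2=M+1$. For small $\ve$ we get
\[
\mathcal Z\le2\ve^{-M}d_\ve+O(\ve^\infty)\le\tfrac12\ve^{M_0}.
\]
By continuity the solution exists on $[0,T]$ and satisfies this bound there. This proves the theorem. The corollary follows from Sobolev embedding and Proposition \ref{app}(3).
\end{proof}

\section{Matching the higher order expansions}\label{S4}

We construct, by induction on $k\ge1$, series $U_\pm$ and $\tU$ such that
\begin{gather}
\cR(U_\pm)=O(\ve^k),\tag{a$_k$}\\
\cN(\tU)=O(\ve^k),\tag{b$_k$}\\
\Pi_\pm\tU-T_\pm=(0,\ve^{k-1}c_\pm)+O(\ve^k)\quad\text{for some }c_\pm(s,t).\tag{c$_k$}
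\end{gather}
In this section $O(\ve^k)$ refers to formal series. For $k=1$ take $U_\pm=(\rho_\pm,\phi_\pm)$ and $\tU=(\theta,\int_0^zu)$.

\subsection{Preparation}
Let $h,c$ be smooth functions of $(s,t)$, and put $\widehat U(z)=\tU(z+\ve^{k-1}h)+(0,\ve^{k-1}c)$. For $k\ge2$ the shift is defined by Taylor's formula. The operator $\cN_0$ commutes with shifts and depends on $\Phi$ only through $\Phi'$. So \eqref{N} gives, for every $k\ge1$,
\begin{equation}\label{shift}
\cN(\widehat U)(z-\ve^{k-1}h)=\cN(\tU)(z)+\ve^k\big(R'\dot h,\ \Phi'\dot h+\dot c-a_3h\big)+O(\ve^{k+1}).
\end{equation}
We also have
\begin{equation}\label{hom}
\Pi_\pm\cN(\tU)=\cN(\Pi_\pm\tU),\qquad\cN(T_\pm)=(\ve\cR_1,\cR_2)(U_\pm)\big|_{y=\ve z}.
\end{equation}

Assume (a$_k$)--(c$_k$). Adding to $\tU$ a term in $\ve^k\cP^2$, we may assume that the remainder in (c$_k$) is $O(\ve^{k+1})$. This preserves (b$_k$). Write $\cN(\tU)=\ve^kE^0+O(\ve^{k+1})$. By \eqref{hom}, (a$_k$) and \eqref{shift} with $h=0$, we have $\Pi_\pm E^0_1=0$. Thus $E_1^0\in\cS$. We look for new series of the form
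\begin{align*}
U_\pm^{\rm new}&=U_\pm+\ve^k(r_\pm,\varphi_\pm),\\
\tU^{\rm new}(z)&=\big(\tU+\ve^k(\varrho,\Psi)\big)(z+\ve^{k-1}h)+(0,\ve^{k-1}c).
\end{align*}

\subsection{The $k$th order outer expansion}
Condition (a$_{k+1}$) is the linearized Euler system
\begin{equation}\label{outer}
\left\{\begin{aligned}
&J^{-1}\pa_t(Jr_\pm)+\dv(\rho_\pm\nabla\varphi_\pm+r_\pm Y_\pm)=\mathfrak f_1^\pm,\\
&\dot\varphi_\pm+Y_\pm\cdot\nabla\varphi_\pm+g'(\rho_\pm)r_\pm=\mathfrak f_2^\pm
\end{aligned}\right.\qquad\text{in }\Omega_\pm,
\end{equation}
with known smooth right sides.

\subsection{The $k$th order inner expansion}
Evaluate (c$_{k+1}$) at $z-\ve^{k-1}h$ and expand. It holds provided that, with outer functions taken on $\Gamma$,
\begin{gather}
c+u_\pm h=\varphi_\pm-c_\pm,\label{hc}\\
\Pi_\pm\varrho=r_\pm-h\,\pa_y\rho_\pm,\qquad\Pi_\pm\Psi'=\pa_y\varphi_\pm-h\,\pa_y^2\phi_\pm.\label{limits}
\end{gather}
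Since $[u]\ne0$, \eqref{hc} determines $h$ and $c$ from $\varphi_\pm$. Choose any $(\varrho,\Psi)\in\cP^2$ which satisfies \eqref{limits}. Put $m=\theta\Psi'+u\varrho$ and $m_\pm=m(\pm\infty)$. By \eqref{shift}, the coefficient of $\ve^k$ in $\cN(\tU^{\rm new})(z-\ve^{k-1}h)$ is $E=(E_1,E_2)$, where
\[
E_1=m'+\theta'\dot h+E^0_1,\qquad E_2=\frac u\theta m+L\varrho+u\dot h+\dot c-a_3h+E_2^0.
\]
If (a$_{k+1}$) and (c$_{k+1}$) hold, then $E\in\cS^2$ by \eqref{hom}. Suppose in addition that
\begin{equation}\label{solv}
\int E_1\,dz=0,\qquad\int(\theta'E_2-uE_1)\,dz=0.
\end{equation}
Then $m^*=-\int_{-\infty}^zE_1$ lies in $\cS$, and by \eqref{kernel} the function $E_2+um^*/\theta$ is orthogonal to $\theta'$. Lemma \ref{ode}(2) gives $\varrho^*\in\cS$ with $L\varrho^*=-E_2-um^*/\theta$. Let $\Psi^*=\int_0^z(m^*-u\varrho^*)/\theta$. Adding $(\varrho^*,\Psi^*)$ to $(\varrho,\Psi)$ preserves \eqref{limits} and makes $E=0$. This is (b$_{k+1}$).

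\subsection{Solving the expansions of $k$th order}
It remains to arrange \eqref{solv}. By \eqref{kernel} these conditions read
\[
[m]=-[\rho]\dot h-\int E_1^0\,dz,\qquad[um]=[\rho](\dot c-a_3h)+\int(\theta'E^0_2-uE^0_1)\,dz.
\]
Let $\kappa=[\rho]/[u]=-\rho_+\rho_-/j$, so that $\kappa u_\mp=-\rho_\pm$. The two conditions are equivalent to
\[
m_\pm=\kappa(\dot c+u_\mp\dot h-a_3h)+\text{known functions}.
\]
By \eqref{hc} and \eqref{limits}, this takes the form
\begin{equation}\label{bc}
\rho_\pm\pa_y\varphi_\pm+u_\pm r_\pm=\kappa\,\dot\varphi_\mp+\beta_\pm[\varphi]+\mathfrak f_3^\pm\quad\text{on }\Gamma,
\end{equation}
with known smooth $\beta_\pm$ and $\mathfrak f_3^\pm$. The following lemma is proved in the Appendix.

\begin{Lemma}\label{linsharp}
For any smooth $\beta_\pm$ and $\mathfrak f_i^\pm$, the problem \eqref{outer}, \eqref{bc} has a solution which is smooth on $\overline{\Omega_\pm}\times[0,T]$.
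\end{Lemma}

This completes the induction. The first step translates $\theta$, and from then on $\theta$, $u$ and $L$ refer to the translated profile. The $k$th step changes the series only by $O(\ve^{k-1})$. In the limit we obtain formal series with
\begin{equation}\label{formal}
\cR(U_\pm)=0,\qquad\cN(\tU)=0,\qquad\Pi_\pm\tU=T_\pm.
\end{equation}

\section{Construction of an approximate solution}\label{S5}

We now prove Proposition \ref{app}.

\underline{Step 1.} Extend the coefficients of $U_\pm$ smoothly to $\T^n$. By Borel's lemma there are functions $(\hat\rho_\pm,\hat\phi_\pm)$, smooth in $(x,t,\ve)$, whose Taylor series at $\ve=0$ are $U_\pm$. The series $\tU-\eta T_+-(1-\eta)T_-$ has coefficients in $\cS^2$. Let $(R^*,\Phi^*)$ be a smooth $\cS^2$-valued function of $\ve$ with this Taylor series. Let $\chi_0(y)$ be a cutoff supported in $\Gamma(\delta_0)$ and equal to $1$ in $\Gamma(\delta_0/2)$. With $z=y/\ve$, and with $\eta$ extended by $0$ and $1$ outside the tube, define
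\begin{equation}\label{UA}
\begin{aligned}
\rho^A&=\eta\hat\rho_++(1-\eta)\hat\rho_-+\chi_0R^*,\\
\phi^A&=\eta\hat\phi_++(1-\eta)\hat\phi_-+\ve\chi_0\Phi^*.
\end{aligned}
\end{equation}

The function $\hat\phi_+-\hat\phi_-$ vanishes for $y=\ve=0$. Hence $\ve^{-1}\eta'(z)(\hat\phi_+-\hat\phi_-)$ has the form $\eta'(z)(zq_1+q_2)$ with $q_1,q_2$ smooth in $(x,t,\ve)$. It follows that in the tube $\mathbf c$ is a function of $(s,t,y,\ve,z)$, bounded with all its derivatives, evaluated at $z=y/\ve$. For $y=\ve=0$ this function is $(\theta,u\pa_y,\theta'\pa_y,\theta'')$. This proves (2).

On $\pm z>0$, the differences $\rho^A-\hat\rho_\pm$ and $\nabla\phi^A-\nabla\hat\phi_\pm$ are functions of the same kind which decrease rapidly in $z$. Setting $y=\ve=0$ in them, with $z$ fixed, therefore costs $O(\ve)$. This proves (3). Moreover, $\rho^A$ is uniformly close to $\theta$ for $|y|\le\sqrt\ve$ and to $\rho_\pm$ elsewhere, so it stays in a compact subset of $\mathcal I$. The polynomial bounds on derivatives are clear from \eqref{UA}.

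\underline{Step 2.} We estimate the residual. Outside $\{|y|\le\sqrt\ve\}$ we have $(\rho^A,\phi^A)=(\hat\rho_\pm,\hat\phi_\pm)+O(\ve^\infty)$ in $\Omega_\pm$. There the residual is $O(\ve^\infty)$ by \eqref{formal}.

For $|y|\le\sqrt\ve$, write \eqref{UA} in the inner variables. This gives a smooth function $\tU^A(s,t,z,\ve)$ whose Taylor series at $\ve=0$ is $\tU$. By \eqref{formal}, all $\ve$-derivatives of $\cN(\tU^A)$ vanish at $\ve=0$. Each $\ve$-derivative at fixed $z$ produces at most one factor $z$. Also $\Phi$ grows at most linearly in $z$, and \eqref{R} is at most quadratic in $\phi$. So $|\pa_\ve^N\cN(\tU^A)|\le C_N(1+|z|)^{N+2}$, and Taylor's formula gives
\[
|\cN(\tU^A)|\le C_N\ve^N(1+|z|)^{N+2}\le C_N\ve^{N/2-1}\quad\text{for every }N.
\]
Thus the residual is $O(\ve^N)$ in $L^\infty$ for every $N$. Each of its $C^l$ norms is bounded by a power of $1/\ve$, so by interpolation it is $O(\ve^\infty)$ in every $C^l$. This proves (1). \qed

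\section{Appendix}

\begin{proof}[Proof of Lemma \ref{linsharp}]
Let $\mathcal V=H^1(\Omega_+)\times H^1(\Omega_-)$. Bulk integrals below are over $\Omega_+\cup\Omega_-$, and we omit the subscripts $\pm$ in them. Eliminate $r$ by the second equation of \eqref{outer}. Multiply the first by $-J\psi$, with $\psi\in\mathcal V$, and use \eqref{bc}. The problem becomes
\begin{equation}\label{weak}
\int\frac J{g'}\ddot\varphi\,\psi\,dx+\mathsf s(\dot\varphi,\psi)+\mathsf a(\varphi,\psi)+\mathsf l(\varphi,\psi)=\langle\mathfrak f,\psi\rangle,
\end{equation}
where $\mathfrak f\in C^\infty([0,T];\mathcal V')$ and
\begin{align*}
\mathsf a(\varphi,\psi)&=\int J\Big(\rho\nabla\varphi\cdot\nabla\psi-\frac1{g'}(Y\cdot\nabla\varphi)(Y\cdot\nabla\psi)\Big)dx,\\
\mathsf s(v,\psi)&=\int\frac J{g'}\big(\psi\,Y\cdot\nabla v-v\,Y\cdot\nabla\psi\big)dx+\int_\Gamma J_0\kappa\,(v_-\psi_+-v_+\psi_-)\,ds,\\
\mathsf l(\varphi,\psi)&=\int(c_0\dot\varphi+c_1\cdot\nabla\varphi+c_2\varphi)\psi\,dx+\sum_{a,b=\pm}\int_\Gamma c_{ab}\varphi_a\psi_b\,ds,
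\end{align*}
with smooth coefficients. The form $\mathsf s$ is skew. The form $\mathsf a$ is symmetric, and $\mathsf a(\varphi,\varphi)\ge c\|\nabla\varphi\|^2$ by \eqref{subsonic}.

Extend the coefficients to $[-\tau,T]$, for a small $\tau>0$, keeping these properties. Extend the sources so that they vanish near $t=-\tau$. Consider Galerkin approximations of \eqref{weak} with zero data at $t=-\tau$. They are smooth in $t$ and vanish near $-\tau$.

Take $\psi=\dot\varphi$ and put $\mathsf e_0=\|\dot\varphi\|^2+\|\varphi\|_{\mathcal V}^2$. The term $\mathsf s$ drops out. For the boundary terms of $\mathsf l$, reflect $\varphi_-$ to $y>0$ and extend $c_{ab}$ with support in the tube. Then
\begin{align*}
\int_\Gamma c_{ab}\varphi_a\dot\varphi_b\,ds={}&-\frac d{dt}\int_{y>0}c_{ab}\varphi_a\pa_y\varphi_b\,dx\\
&+\int_{y>0}\big(\pa_t(c_{ab}\varphi_a)\pa_y\varphi_b-\pa_y(c_{ab}\varphi_a)\dot\varphi_b\big)dx.
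\end{align*}
The last integral is $O(\mathsf e_0)$, and the integral under $d/dt$ is $O(\|\varphi\|\mathsf e_0^{1/2})$. Integrate in time, integrate $\langle\mathfrak f,\dot\varphi\rangle$ by parts, and use $\|\varphi(t)\|^2\le C\int_{-\tau}^t\mathsf e_0$. We obtain
\begin{equation}\label{gal}
\mathsf e_0(t)\le C\|\mathfrak f(t)\|_{\mathcal V'}^2+C\int_{-\tau}^t\big(\mathsf e_0+\|\pa_t\mathfrak f\|_{\mathcal V'}^2\big)dt'.
\end{equation}

Next let $v=\pa_t^l\varphi$ and $\mathsf e_l=\|\dot v\|^2+\|v\|_{\mathcal V}^2$. Then $v$ solves an equation of the form \eqref{weak}. Indeed, the new term $l\,\dot{\mathsf s}(v,\psi)$ is of type $\mathsf l$ after an integration by parts, and so are the terms with $v$ or $\dot v$ which come from differentiating $J/g'$ and $c_0$. All terms with $\pa_t^i\varphi$, $i<l$, go into the source $\mathfrak f_l$. It satisfies
\[
\|\mathfrak f_l\|_{\mathcal V'}^2\le C_l\Big(1+\sum_{i<l}\mathsf e_i\Big),\qquad
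\|\pa_t\mathfrak f_l\|_{\mathcal V'}^2\le C_l\Big(1+\sum_{i\le l}\mathsf e_i\Big).
\]
By \eqref{gal}, Gronwall's inequality and induction, every $\mathsf e_l$ is bounded independently of the Galerkin dimension. In the limit we get a solution $\varphi\in C^\infty([-\tau,T];\mathcal V)$.

Finally, suppose that all time derivatives of $\varphi_\pm$ are bounded in $H^q(\Omega_\pm)$ for some $q\ge1$. For each $t$, \eqref{weak} is a conormal boundary value problem for the elliptic form $\mathsf a$ on each of $\Omega_\pm$. Its interior data lie in $H^{q-1}$ and its boundary data lie in $H^{q-1/2}$. Hence $\varphi_\pm$ is bounded in $H^{q+1}$. Applying this successively to the differentiated equations gives the same for all $\pa_t^l\varphi_\pm$. By induction on $q$, the solution is smooth.
\end{proof}

\end{document}
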